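# The word problem for finite matrix groups is equivalent to the discrete logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any matrix group over any finite field, given by any generators. We show that the order of $G$, membership in $G$, and an expression of a member in the generators can all be computed in randomized polynomial time with an oracle for discrete logarithms. Babai, Beals and Seress proved this in odd characteristic with an additional oracle for factoring integers. We remove both restrictions. It follows that these problems are solvable in quantum polynomial time over all finite fields, and in classical quasi-polynomial time, unconditionally, in every fixed characteristic.

## 1. Introduction

A *straight-line program* (SLP) in a set $X$ of group elements is a sequence whose terms are elements of $X$, or inverses or products of earlier terms. The *word problem*, or *constructive membership problem*, is the following. Given $X\subset GL_n(\mathbb F)$ and a matrix $g$, decide whether $g\in\langle X\rangle$, and if so find an SLP in $X$ ending in $g$.

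Gaussian elimination solves this problem for the elementary generators of $SL_n$. Bhunia's thesis [Bh], motivated by the matrix group recognition project, does the same for symplectic and split orthogonal similitude groups with their Chevalley generators. The question behind that project concerns arbitrary groups and arbitrary generators. It goes back to Babai and Szemerédi [BS], who showed in 1984 that short SLPs always exist.

### Previous results

Luks [Lu] treated solvable groups, and Babai and Beals [BB] showed how to compute the nonabelian normal structure. The best general theorem is due to Babai, Beals and Seress [BBS]: in **odd characteristic**, order and constructive membership are computable in randomized polynomial time, given oracles for **factoring and discrete logarithms**.

In characteristic 2 the known results depend on recognition algorithms for individual families of simple groups.

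* Given discrete logarithms, such algorithms exist for classical groups [CLO, DLO], and for exceptional groups other than the Suzuki groups, the Ree groups and ${}^3D_4(2^k)$ [LO].
* Suzuki groups can be handled in their natural representation [Bä, BrB1]. The recent algorithm for their arbitrary representations takes time roughly linear in the field size [BrB2].
* Holt, Leedham-Green and O'Brien [HLO] find composition factors in Las Vegas polynomial time with oracles, provided that no factor is ${}^2B_2$, ${}^2G_2$, ${}^2F_4$ or ${}^3D_4(2^k)$.

On a quantum computer, polynomial time was known for solvable groups [Wa] and, by [BBS], in odd characteristic. For general groups, the order is known to be verifiable with a classical witness [LNT].

### New results

**Theorem 1.** *There is a randomized algorithm which, given a finite field $\mathbb F$ of any characteristic $p$, a set $X\subset GL_n(\mathbb F)$, a matrix $g$ and $\varepsilon>0$,*

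1. *computes $|\langle X\rangle|$;*
2. *decides whether $g\in\langle X\rangle$, and if so returns an SLP for $g$ in $X$.*

*It errs with probability at most $\varepsilon$. It runs in time polynomial in $n$, $|X|$, $\log|\mathbb F|$ and $\log(1/\varepsilon)$, given an oracle for discrete logarithms in finite fields of characteristic $p$.*

For $n=1$, an SLP yields a discrete logarithm. So the word problem for matrix groups of characteristic $p$ is randomized polynomial-time *equivalent* to the discrete logarithm problem in characteristic $p$.

**Corollary 2.** *Order and constructive membership for matrix groups over all finite fields are computable in bounded-error quantum polynomial time.*

**Corollary 3.** *Over $\mathbb F_{p^f}$, both problems are solvable with no oracle in classical randomized time $(pnf)^{O(\log(2nf))}|X|^{O(1)}$. For subgroups of $GL_n(\mathbb F_2)$ the time is $n^{O(\log n)}|X|^{O(1)}$.*

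To my knowledge, Theorem 1 is new in characteristic 2 even if factoring is allowed, and Corollary 3 is new for every $p$.

The algorithm is Monte Carlo: positive membership answers are certified, but orders and negative answers are not. The proof uses the classification of finite simple groups, and the exponents in the running time are far from practical.

### Method

We never construct an isomorphism to a standard copy of a group over a large field. Instead we write a target as a product of boundedly many elements of cyclic tori by solving polynomial equations, and then take discrete logarithms. A parity argument (Lemma 4.1) makes this work for Suzuki and Ree groups too. In large rank, we apply this inside subgroups of bounded dimension to construct the matrices needed for one step of block Gaussian elimination.

Several ingredients have precedents. Solving for a torus element and taking its logarithm appears in rank one in [CLO, Bä]. The point counts are in the spirit of [HP, LP]. Finding the Lie algebra in $V\otimes V^*$ is in the spirit of [Ry], and powering to elements of small support follows [KS]. Section 3 follows ideas of [Lu, BBS].

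## 2. Conventions and quoted results

By restricting scalars we assume that $\mathbb F=\mathbb F_p$. We may also assume $n\ge2$. "Polynomial time" means randomized polynomial time with the oracle. Each subroutine is run with exponentially small error probability, and we ignore these errors.

The oracle returns $\log_\omega b$ when $\omega$ generates the multiplicative group of an explicitly given field. It also lets us find such an $\omega$. Indeed, a random element is a generator with inverse-polynomial probability, and a non-generator is exposed by checking the oracle's answers for random $b$. Euclid's algorithm then solves the order and word problems in multiplicative subgroups of fields.

*Bounded* means bounded by an absolute constant. We write $A\lesssim B$ if $A\le n^CB$ for an absolute constant $C$. A prime power $q$ is *large* if $q\ge n^{C_0}$. Here $C_0$ is an absolute constant, chosen sufficiently large in terms of the finitely many other constants below. We write $\operatorname{Rad}G$ for the solvable radical.

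We use the following results. None needs an oracle.

**(Q1)** In polynomial time one can generate random elements of $\langle X\rangle$, with SLPs, whose distribution is exponentially close to uniform [Ba]. We treat them as uniform. One can also compute normal closures and derived series [BCFLS]. Hence one can test whether an element of $G$ lies in $\operatorname{Rad}G$.

**(Q2)** Over finite fields one can, in polynomial time, factor polynomials, find composition series of modules, and find the primitive idempotents of commutative semisimple algebras [Ró]. Order and constructive membership in permutation groups take polynomial time [Se].

**(Q3)** For $G\le GL_n(\mathbb F_p)$, with $p$ arbitrary, one can compute $|G/\operatorname{Rad}G|$ in polynomial time. For each simple factor of the socle of $G/\operatorname{Rad}G$, one can find elements of $G$ whose images generate it [BB, BBS].

**(Q4)** Let $T$ be a black-box simple group of known name which is alternating [BLNPS] or classical over $\mathbb F_q$ [KS]. One can construct an effective isomorphism from $T$ to its standard copy, and obtain from the image of any element an SLP for it in the given generators. The time is polynomial in the input length and, in the classical case, in $q$.

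**(Q5)** A nonabelian finite simple group $T$ has $|\operatorname{Out}T|=O(\log|T|)$. It is determined by its order, except for the pairs $A_8,PSL_3(4)$ and $B_l(q),C_l(q)$ [KLST]. If $T$ has Lie type over a large field $\mathbb F_q$, its nontrivial projective representations in characteristic not dividing $q$ have degree at least $(q-1)/2$ [LS]. In particular, its proper subgroups have index greater than $(q-1)/2$.

Standard facts on groups of Lie type are in [MT].

### Sifting

A *step* for $G=\langle X\rangle$ consists of a proper subgroup $H<G$ and a polynomial-time procedure with the following property. Given $g\in G$, it returns an SLP in $X$ for some $t\in gH$, and the distribution of the output depends only on $gH$. Generators of $H$ need not be known.

A step for an efficiently computable homomorphic image of $G$ pulls back to a step for $G$.

**Lemma 2.1.** *Suppose a step can be constructed in polynomial time for every nontrivial subgroup of $G$ given by generators. Then the word problem for $G$ is solvable in polynomial time.*

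*Proof.* If $g$ is uniform in $G$, then $t^{-1}g$ is uniform in $H$. Thus $O(n^2\log p+\log(1/\delta))$ samples give generators of $H$, with SLPs, except with probability $\delta$.

Iterating gives a chain $G=G_0>G_1>\dots>G_k=1$ with $k\le n^2\log_2p$. Given a matrix $g$, apply the steps in turn, replacing $g$ by $t^{-1}g$ each time, and concatenate the programs. If $g\in G$, this produces an SLP for $g$. Impose a time limit and evaluate the resulting SLP, so that non-members are always rejected. ∎

## 3. Reduction to simple groups over large fields

**Lemma 3.1.** *Let $G\le GL_n(\mathbb F_p)$ be irreducible, and let $R$ be a noncentral solvable normal subgroup. Then $G$ has an orbit of size between $2$ and $n^3$ in its conjugation action on matrices. Such an orbit can be found in polynomial time from generators of $G$ and $R$.*

*Proof.* Let $B$ be the last term of the derived series of $R$ that is not central in $G$. By Clifford's theorem, the matrix algebra $\mathbb F_p[B]$ is semisimple. Let $E$ be its centre.

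If $E$ is not a field, then $G$ permutes its primitive idempotents transitively, and there are at most $n$ of them. If $E$ is a field not centralized by $G$, then some basis element of $E$ has an orbit of between $2$ and $n$ Galois conjugates.

Otherwise $E$ is a field centralized by $G$, and $B'\le Z(B)\le E^\times$. Each $c\in B$ is a common eigenvector for the $E$-linear conjugation action of $B$, with character $x\mapsto[c,x]$. Different cosets of $Z(B)$ give different characters. So coset representatives are linearly independent, and $|B:Z(B)|\le n^2$.

Take a generator $b$ of $B$ that is not central in $G$. Two $G$-conjugates of $b$ in the same coset of $Z(B)$ differ by a scalar in $E$ and have the same determinant over $E$. There are at most $n$ such scalars. Thus $b$ has at most $n^3$ conjugates. ∎

**Proposition 3.2.** *Given $1\ne G\le GL_n(\mathbb F_p)$, one can find in polynomial time an efficiently computable epimorphism $G\to\bar G\neq1$, together with $|\bar G|$, such that one of the following holds.*

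*(a) We have a step for $\bar G$ whose subgroup is trivial.*

*(b) $\bar G\le GL_{n'}(\mathbb F_p)$ with $n'\le n^2$, and $\bar G$ is simple of Lie type over $\mathbb F_q$, where $q$ is a large power of $p$.*

*If $G$ is solvable, then (a) holds.*

*Proof.* Compute a composition series of $\mathbb F_p^n$. If $G$ is trivial on all its factors, then $G$ is unitriangular. The first nonzero superdiagonal gives a homomorphism to a vector space, and linear algebra gives (a).

Otherwise replace $G$ by a nontrivial irreducible image. If $G$ is abelian, it lies in the field $\mathbb F_p[G]$, and the oracle gives (a). If $G$ is solvable and nonabelian, Lemma 3.1 and (Q2) give (a).

Now let $G$ be nonsolvable, and apply (Q3). Commutator tests modulo $\operatorname{Rad}G$ compute the permutation action of $G$ on the simple factors of the socle. If this action is nontrivial, we have (a).

Otherwise fix one factor $T$, and let $C$ be the kernel of the action of $G$ on $T$. Taking a normal closure and the last term of its derived series gives a perfect $N\trianglelefteq G$ that maps onto $T$. Thus $N/\operatorname{Rad}N\cong T$.

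For $g\in G$, the group $C\cap\langle g,N\rangle$ is solvable, and the corresponding quotient of $\langle g,N\rangle$ is almost simple. So $g$ induces an inner automorphism of $T$ exactly when
$$|\langle g,N\rangle/\operatorname{Rad}\langle g,N\rangle|=|T|.$$
We can test this by (Q3). Hence we can compute the regular permutation representation of the image of $G$ in $\operatorname{Out}T$. If it is nontrivial, we have (a). Assume therefore that $G/C\cong T$.

We can compute in $G/C$ as a black-box group. Its order gives at most two possible names, and we try both. If $T$ is alternating, or classical over a field that is not large, (Q4) gives (a). If $T$ is sporadic, or exceptional over a field that is not large, then $|T|=n^{O(1)}$ and enumeration gives (a).

It remains to treat $T$ of Lie type over a large field $\mathbb F_q$. The group $N$ is completely reducible. Let $N_1$ be its image on a nontrivial irreducible constituent. Since $N$ is perfect, every nontrivial quotient of $N$ maps onto $T$.

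Suppose $\operatorname{Rad}N_1$ is not central in $N_1$. By Lemma 3.1, $T$ is then a quotient of a permutation group of degree at most $n^3$. Projecting a chain of point stabilizers to $T$ gives a proper subgroup of index at most $n^3$, contrary to (Q5).

Hence every such $N_1$ is quasisimple, and so is $N$. By (Q5) again, $q$ is a power of $p$. An automorphism of a perfect group that is trivial modulo the centre is trivial, so $C=C_G(N)$. The conjugation action of $G$ on $\mathbb F_p[N]$ therefore has image $T$, and gives (b). ∎

With Lemma 2.1, this already gives a case we shall use as a subroutine.

**Corollary 3.3.** *The word problem for solvable matrix groups is solvable in polynomial time.*

## 4. Groups generated by tori

Let $K=\overline{\mathbb F}_p$, and let $q$ be a large power of $p$. We work in one of two settings, indexed by $e\in\{1,2\}$.

* **$e=1$.** For $x\in\mathbb F_q^k$ put $\hat x=x$. Let $\sigma$ be the coordinatewise $q$-th power map on $K^k$.
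* **$e=2$.** Here $p\in\{2,3\}$ and $q=p^{2m+1}$. Let $\theta(a)=a^{p^{m+1}}$. For $x\in\mathbb F_q^k$ put $\hat x=(x,\theta x)$. On $K^{2k}$ define
$$\sigma(x,y)=(y^{p^m},x^{p^{m+1}}).$$

In both settings $\sigma^e$ is the $q$-th power map, so $\sigma$ is a Zariski homeomorphism. Its fixed points are exactly the points $\hat x$.

A polynomial map $f$ over $\mathbb F_q$ extends to a polynomial map $\hat f$ that commutes with $\sigma$ and satisfies $\hat f(\hat x)=\widehat{f(x)}$. For $e=2$ take $\hat f(x,y)=(f(x),f^\theta(y))$, where $\theta$ acts on the coefficients.

Call a closed set *bounded* if it is defined by polynomials of bounded degree in boundedly many variables. Call a matrix group bounded if its closure in matrix space is. We use the following standard uniformity facts, valid in all characteristics (see [BGT, §3 and Appendix A]).

* A bounded set has boundedly many irreducible components, each bounded.
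* Under maps of bounded degree, preimages and closures of images of bounded sets are bounded.
* For a dominant map of bounded degree between bounded irreducible sets of equal dimension, the fibres over the complement of some proper bounded closed set are finite and of bounded size.

**Lemma 4.1.** *Let $Y\subset K^{ek}$ be closed.*

*(a) If $Y$ is irreducible and $\sigma Y=Y$, then $e$ divides $\dim Y$.*

*(b) If $Y$ is bounded, then it contains $O(q^{\dim Y/e})$ fixed points of $\sigma$.*

*Proof.* (a) Let $e=2$. Degrees of dominant maps multiply, so
$$(\deg\sigma|_Y)^2=[K(Y):K(Y)^q]=q^{\dim Y}.$$
Since $q$ is an odd power of $p$, the dimension is even.

(b) First, $\sigma^{-1}Y$ is bounded. For $e=2$ this follows from
$$h(y^{p^m},x^{p^{m+1}})=h_1(y,x^p)^{p^m},$$
where $h_1$ is obtained by taking $p^m$-th roots of the coefficients of $h$, and $p\le3$. For $e=1$ use $h(x^q)=h_1(x)^q$ in the same way.

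We prove the bound $O(q^{\lfloor\dim Y/e\rfloor})$ by induction on the dimension. We may assume $Y$ is irreducible of positive dimension. If $\sigma Y\ne Y$, its fixed points lie in $Y\cap\sigma^{-1}Y$, which has smaller dimension.

If $\sigma Y=Y$, choose a coordinate $x_i$ (for $e=2$, a pair $(x_i,y_i)$) that is nonconstant on $Y$. Setting it equal to $\hat a$, for $a\in\mathbb F_q$, gives $q$ proper bounded subsets that cover the fixed points. By induction and (a), each contains $O(q^{\dim Y/e-1})$ of them. ∎

Say that $\Sigma\subset\mathbb F_q^k$ is *thick* in a bounded irreducible closed set $Y$ if
$$\hat\Sigma\subset Y\qquad\text{and}\qquad|\Sigma|\gtrsim q^{\dim Y/e}.$$
For a connected matrix group, thickness refers to its closure. Since $q$ is large, Lemma 4.1(b) gives:

> $(*)$ A proper bounded closed subset of $Y$ contains fewer than half of the points of $\hat\Sigma$.

Applying this to $Y\cap\sigma^{-1}Y$ shows that $\sigma Y=Y$.

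**Lemma 4.2 (inversion).** *Let $\Sigma$ be thick in $Y$. Suppose we have bounded-degree equations for $Y$ over $\mathbb F_q$ and a polynomial-time membership test for $\Sigma$. Let $f:\mathbb F_q^k\to\mathbb F_q^{k'}$ be a given polynomial map, with $k'$ and the degree bounded. Let $Z$ be the closure of $\hat f(Y)$.*

*Then there is a polynomial-time algorithm which, on input $z$, either fails or returns $s\in\Sigma$ with $f(s)=z$. Its success probabilities $\pi(z)$ satisfy*
$$\sum_z\pi(z)\gtrsim q^{\dim Z/e}.$$

*Proof.* For $I\subset\{1,\dots,k\}$ put $f_I(x)=(f(x),(x_i)_{i\in I})$. For each of the boundedly many sets $I$, the algorithm chooses $a\in\mathbb F_q^I$ uniformly and forms the system
$$\xi\in Y,\qquad \hat f_I(\xi)=\widehat{(z,a)}.$$
This system has bounded size and degree. Elimination decides, with boundedly many field operations, whether it has finitely many solutions over $K$. If it does, elimination gives a nonzero univariate equation of bounded degree for each coordinate. By (Q2) we then list the solutions over $\mathbb F_q$, and look for one of the form $\hat s$ with $s\in\Sigma$.

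For the analysis, let $Z_I$ be the closure of $\hat f_I(Y)$. It is irreducible and $\sigma$-stable. Adding one index to $I$ raises $\dim Z_I$ by at most $e$. By Lemma 4.1(a), the increase is therefore exactly $0$ or $e$.

Choose $I$ maximal subject to $\dim Z_I=\dim Z+e|I|$. Every remaining coordinate is then algebraic over $K(Z_I)$. Hence
$$\dim Y=\dim Z_I=\dim Z+e|I|.$$
By $(*)$, at least half of $\hat\Sigma$ lies in fibres of $\hat f_I|_Y$ of bounded size. So the number of pairs $(z,a)\in f_I(\Sigma)$ with finite fibre is
$$\gtrsim q^{\dim Y/e}=q^{\dim Z/e+|I|}.$$
For each such pair, the algorithm succeeds on input $z$ if it draws $a$. It does so with probability $q^{-|I|}$. ∎

**Proposition 4.3.** *Let $k,\nu$ be bounded, and let $y_1,\dots,y_\nu\in GL_k(\mathbb F_q)$. Suppose each $\langle y_i\rangle$ is thick in a bounded torus $\mathbf T_i\le GL_k(K)^e$. Let $H=\langle y_1,\dots,y_\nu\rangle$, and let $\mathbf H$ be the closed group generated by the $\mathbf T_i$. Then:*

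*(a) $\mathbf H$ is connected and bounded, and its set $\mathbf H^\sigma$ of fixed points satisfies $|\mathbf H^\sigma|\lesssim|H|$.*

*(b) Given only the $y_i$ and an element of $H$, one can find an SLP for that element in polynomial time.*

*Proof.* The closures of $(\mathbf T_1\cdots\mathbf T_\nu)^j$ in $GL_k(K)^e$ form an increasing chain of irreducible sets. Once two consecutive terms agree, the chain is constant and equal to $\mathbf H$. This happens by $j=ek^2$. So $\mathbf H$ is connected and bounded.

Next we compute equations for the closure $Y_i$ of $\mathbf T_i$. Let $D$ be a constant bounding their degrees, and let $\mathcal P$ be the space of polynomials of degree at most $D$. By $(*)$, a member of $\mathcal P$ vanishes on $Y_i$ exactly when it vanishes at all powers of $\hat y_i$. Translation by $\hat y_i$ is a linear operator on $\mathcal P$. By Cayley–Hamilton, it therefore suffices to impose vanishing at the first $\dim\mathcal P$ powers. This is a linear system over $\mathbb F_q$.

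Apply Lemma 4.2 with
$$\Sigma=(\langle y_1\rangle\times\dots\times\langle y_\nu\rangle)^{ek^2},\qquad Y=(Y_1\times\dots\times Y_\nu)^{ek^2},$$
and with $f$ the product map. Corollary 3.3 supplies the membership test for $\Sigma$. The function $\pi$ is supported on $H$, so
$$|H|\ \ge\ \sum_{z\in H}\pi(z)\ \gtrsim\ q^{\dim\mathbf H/e}\ \gtrsim\ |\mathbf H^\sigma|\ \ge\ |H|.$$
This proves (a). It also shows that the algorithm succeeds on a uniform element of $H$ with probability $\gtrsim1$.

Given $h\in H$, run the algorithm on $rh$ for random $r\in H$ until it succeeds. This writes $rh$ as a product of elements of the groups $\langle y_i\rangle$. Corollary 3.3 gives SLPs for these factors, and $r$ comes with an SLP. ∎

## 5. Preparations for case (b)

In Sections 5–7, $S\le GL(V)$ is a group as in Proposition 3.2(b), with $V=\mathbb F_p^{n'}$. We construct a step for $S$.

Write $S=\mathbf G^F/Z(\mathbf G^F)$, where $\mathbf G$ is simple and simply connected of rank $l$, and $F$ is a Steinberg endomorphism. Take $e=2$ for Suzuki and Ree groups, and $e=1$ otherwise.

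Since $S$ is a section of $GL_n(\mathbb F_p)$, we have $l\le n$ and $\log_pq\le n^2$, and its unipotent elements have order dividing $p^n$. From $|S|$ we know $q$, and we know the type up to two possibilities.

### Guessing

A *candidate* consists of a proper subgroup $P<S$ with an efficient membership test, and a polynomial-time procedure. On input $s$, the procedure either fails or returns a verified SLP for an element of $sP$. Its behaviour must depend only on $sP$.

Call a candidate *good* if it succeeds on uniform input with probability at least $1/2$. Sampling lets us accept good candidates and reject those whose success probability is below $1/4$. An accepted candidate gives a step: apply it to $rs$ for random $r$ until it succeeds, and multiply the output by $r^{-1}$.

It therefore suffices to produce a good candidate with inverse-polynomial probability. In particular, we may guess the type of $S$ and boundedly many other choices, each among polynomially many options. We abort any run that exceeds the time needed when the guesses are correct.

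### A small module

**Lemma 5.1.** *Some composition factor $W$ of the $\mathbb F_qS$-module $V\otimes V^*\otimes\mathbb F_q$ satisfies $W\otimes K\cong L|_S$, where $L$ is a nontrivial composition factor of the $\mathbf G$-module $\operatorname{Lie}\mathbf G$.*

*Proof.* Since $S$ is not a $p$-group, $V\otimes K$ has a nontrivial composition factor. By Steinberg's restriction and tensor product theorems [St1], this factor is the restriction of a $\mathbf G$-module $M^{(p^i)}\otimes M'$. Here $M$ is nontrivial, irreducible and $p$-restricted, and the superscript denotes a Frobenius twist.

Let $\mu$ be the highest weight of $M$. Some simple root $\alpha$ has $0<\langle\mu,\alpha^\vee\rangle<p$, so the root vector $e_\alpha$ acts nontrivially on $M$. Thus the image of the equivariant map $\operatorname{Lie}\mathbf G\to M\otimes M^*$ has a nontrivial composition factor $L$. Since $M'\otimes M'^*$ contains the trivial module, $L^{(p^i)}|_S$ is a subquotient of $V\otimes V^*\otimes K$.

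The highest weight of $L$ is a dominant root. So it is restricted, or $p=2$ and it is twice a fundamental weight. In either case $L|_S$ is irreducible by [St1]. As $V$ is defined over $\mathbb F_p$, the composition factors of $V\otimes V^*\otimes K$ are permuted by Frobenius twisting. Hence $L|_S$ itself occurs.

Finally, the $q$-power Frobenius of $\mathbf G$ agrees on $\mathbf G^F$ with a graph automorphism, possibly trivial. Graph automorphisms fix dominant roots. So the traces of $L|_S$ lie in $\mathbb F_q$, and $L|_S$ is realizable over $\mathbb F_q$. Its $\mathbb F_q$-form is the required $W$. ∎

We compute the composition factors by (Q2) and guess $W$. Since $S$ is simple, it acts faithfully on $W$. From now on we regard $S$ as a subgroup of $GL(W)$.

**Lemma 5.2.** *Let $\mathbf T$ be an $F$-stable maximal torus and let $A\subset\mathbf T^F$. The semisimple part of a uniform element of $\mathbf G^F$ is conjugate into $A$ with probability at least $|A|/|N_{\mathbf G}(\mathbf T)^F|$.*

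*Proof.* This is standard. By [St2, §§14–15], for semisimple $t$ the number of unipotent elements of $C_{\mathbf G}(t)^F$ equals the number of $F$-stable maximal tori containing $t$. Sum this equality over all $t$ conjugate into $A$, and keep only the $|\mathbf G^F:N_{\mathbf G}(\mathbf T)^F|$ conjugates of $\mathbf T$. ∎

## 6. Rank at most eight

**Proposition 6.1.** *If $l\le8$, a step for $S$ with trivial subgroup can be constructed in polynomial time.*

*Proof.* **The ambient group.** Put $k=\dim W\le248$. Let $\rho:\mathbf G\to GL_k(K)$ be the representation $L$, written in a basis of $W$. If $e=1$, put $\hat\rho=\rho$.

If $e=2$, write $F=\gamma\phi^m$, where $\phi$ is the $p$-power Frobenius and $\gamma$ is the special isogeny with $\gamma^2=\phi$. On $\mathbf G^F$ we have $\gamma=\phi^{m+1}$. Since $L$ is defined over $\mathbb F_p$, some conjugate $\rho'$ of $\rho\circ\gamma$ satisfies $\rho'(s)=\theta(\rho(s))$ for all $s\in\mathbf G^F$. Put $\hat\rho=(\rho,\rho')$.

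In both cases $\mathbf S=\hat\rho(\mathbf G)$ contains $\hat S$. The weights of $\hat\rho$ are bounded, so the maximal tori of $\mathbf S$ are bounded. Boundedly many of them generate $\mathbf S$, so $\mathbf S$ is bounded, as in Proposition 4.3. By the order formulas, $S$ is thick in $\mathbf S$.

**A thick cyclic subgroup.** The group $\mathbf G^F$ has a maximal torus $\mathbf T^F$ of the following order.

| Type | Order of the torus |
|---|---|
| $A_l$ | $(q^{l+1}-1)/(q-1)$ |
| ${}^2A_l$ | $(q^{l+1}+(-1)^l)/(q+1)$ |
| $B_l,\ C_l,\ D_l$ | $q^l-1$ |
| ${}^2D_l$ | $q^l+1$ |
| $G_2$ | $q^2-q+1$ |
| ${}^3D_4,\ F_4$ | $q^4-q^2+1$ |
| $E_6,\ {}^2E_6$ | $q^6\pm q^3+1$ |
| $E_7$ | $(q+1)(q^6-q^3+1)$ |
| $E_8$ | $\Phi_{30}(q)$ |
| ${}^2B_2,\ {}^2G_2$ | $q+\sqrt{pq}+1$ |
| ${}^2F_4$ | $q^2+\sqrt{2q^3}+q+\sqrt{2q}+1$ |

Each has a cyclic subgroup of bounded index. Indeed, $F$ acts on the character lattice $\Lambda$ as $p^j\tau$, where $\tau$ comes from a fixed finite list of integer matrices. For the tori listed, $\tau$ has distinct eigenvalues. So $\Lambda$ has a cyclic $\mathbb Z[\tau]$-submodule of bounded index. On the dual group $\Lambda/(F-1)\Lambda$ of $\mathbf T^F$, the map $\tau$ is multiplication by an integer, namely an inverse of $p^j$. The image of that submodule is therefore a cyclic group of bounded index.

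Choose $s\in S$ at random and put $y=s^{p^n}$. Apply Lemma 5.2 to the generators of the cyclic subgroup. It shows that, with probability at least $c/\log q$, the element $y$ has order at least $c\,q^{l/e}$ and $\hat y$ lies in a maximal torus $\mathbf T_0$ of $\mathbf S$. Here $c>0$ is absolute. Then $\langle y\rangle$ is thick in $\mathbf T_0$.

**Generation.** Fix a noncentral $t\in\mathbf T_0$. Suppose boundedly many conjugates of $\mathbf T_0$ generate $\mathbf H\ne\mathbf S$. Then
$$\{h\in\mathbf S: hth^{-1}\in\mathbf H\}$$
is a bounded closed set. It is proper because the conjugates of $t$ generate $\mathbf S$. By $(*)$, adjoining the conjugate of $\mathbf T_0$ by a random element of $\hat S$ raises $\dim\mathbf H$ with probability at least $1/2$.

So, with probability bounded away from zero, $\dim\mathbf G$ random conjugates of $y$ satisfy the hypotheses of Proposition 4.3 with $\mathbf H=\mathbf S$. The subgroup $H$ that they generate has $|S:H|\lesssim1$. Hence $H=S$ by (Q5). Proposition 4.3(b) now gives a good candidate with $P=1$. ∎

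## 7. Rank greater than eight

Now $S$ is the simple quotient of $SL_d(q)$, $SU_d(q)$, $Sp_d(q)$ or $\Omega_d^\epsilon(q)$, with $10\le d\le3n$. In characteristic 2 we regard type $B$ as type $C$. Let $V_0$ be the natural module. It is used only in the analysis; the algorithm computes in $W$.

In the cases with a form, take a hyperbolic pair $v_+,v_-$ with orthogonal complement $V_1$, and put
$$V_0=\langle v_+\rangle\oplus V_1\oplus\langle v_-\rangle,\qquad \lambda(t)=\operatorname{diag}(t,1_{V_1},t^{-1}).$$
In the linear case, put $V_0=\langle v_+\rangle\oplus V_1$, $v_-=0$ and $\lambda(t)=\operatorname{diag}(t,1_{V_1})$.

### A grading

**Lemma 7.1.** *With inverse-polynomial probability, a suitable power $y$ of a random element of $S$ is conjugate to the image of $\lambda(b)$, for some $b\in\mathbb F_q^\times$ of order at least $(q-1)/d$.*

*Proof.* In the linear case, take the torus of elements $x=(a,s)$, where $s\in\mathbb F_{q^{d-1}}^\times$ acts on $V_1$ and has norm $a^{-1}$. For $\kappa=(q^{d-1}-1)/(q-1)$ we have $x^\kappa=a^{-1}\lambda(a^d)$.

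In the other cases, the isometry group of $V_1$ has a maximal torus that is cyclic of order $q^j+1$, or a product of cyclic groups of orders $q^j+1$ and $q+1$. The second option is used for unitary spaces of even dimension and orthogonal spaces of plus type. Together with the diagonal torus on $\langle v_+,v_-\rangle$, it determines a maximal torus of $\mathbf G$.

Put $\kappa=(q+1)(q^j+1)$, and let $x$ be an element of this torus with $xv_+=av_+$. In the symplectic and orthogonal cases, $x^\kappa$ acts as $\lambda(a^4)$, and $a$ ranges over a subgroup of index at most $2$ in $\mathbb F_q^\times$. In the unitary case, $x^\kappa$ acts as $\lambda(a^{2(q+1)})$, and $a$ ranges over $\mathbb F_{q^2}^\times$.

In every case, $x^\kappa$ acts as a scalar multiple of $\lambda(b)$, where $x\mapsto b$ is a homomorphism onto a subgroup of $\mathbb F_q^\times$ of index at most $d$. Also $|N_{\mathbf G}(\mathbf T)^F:\mathbf T^F|=O(d)$. Apply Lemma 5.2 to the elements that map to generators of this subgroup, and use the exponent $p^n\kappa$. ∎

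Assume we have such a $y$. Choose the decomposition of $V_0$ so that $y$ is the image of $\lambda(b)$.

The weights of $L$ are roots or zero, and their pairings with $\lambda$ lie in $[-2,2]$. Hence
$$W=\bigoplus_{j=-2}^2W_j,\qquad W_j=\ker(y-b^j),$$
where some summands may be zero. We compute the eigenspaces of $y$ and guess their order.

Define two subgroups of $GL(W\otimes K)$. Let $\mathbf P$ stabilize every sum $\bigoplus_{i\ge j}W_i\otimes K$. Let $\mathbf U$ consist of the elements $u$ for which $u-1$ strictly lowers degrees.

If $s\in\mathbf U\mathbf P$, write $u(s)$ for its unique factor in $\mathbf U$. Block Gaussian elimination decides whether $u(s)$ exists and computes it. It has entries in $\mathbb F_q$ when $s$ does, and it depends only on $s\mathbf P$.

### SLPs for elimination matrices

**Lemma 7.2.** *Let $h\in S$ and $H=\langle y,hyh^{-1}\rangle$. If $z\in H\cap\mathbf U\mathbf P$, then $u(z)\in H$, and an SLP for $u(z)$ in $y,hyh^{-1}$ can be found in polynomial time.*

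*Proof.* **Bounded dimension.** Every root vector acts nontrivially on $V_0\otimes K$. So $L$ is a subquotient of $\operatorname{End}(V_0\otimes K)$.

Lift the two generators of $H$ to $\lambda(b)$ and a conjugate of it. Each differs from the identity by a map of rank at most $2$. Let $A$ be the sum of the images of these two maps, and $B$ the intersection of their kernels. Every element $x$ of the lifted group satisfies $x-1\in\operatorname{Hom}(V_0/B,A)$, a space of dimension at most $16$. So the operators $\xi\mapsto x\xi x^{-1}$ span a space of dimension at most $17^2$. Thus the algebra $\mathcal A=\mathbb F_q[H]\subset\operatorname{End}W$ has dimension at most $289$.

The projections $\pi_j$ onto the $W_j$ are polynomials in $y$. Therefore the one-dimensional tori
$$\mathbf T_1=\Big\{\sum_j t^j\pi_j:t\in K^\times\Big\},\qquad\mathbf T_2=h\mathbf T_1h^{-1}$$
lie in $\mathcal A\otimes K$. In the regular representation of $\mathcal A$ they are bounded, and $\langle y\rangle$ and $\langle hyh^{-1}\rangle$ are thick in them.

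Let $\mathbf H$ be the group they generate, and put $H^*=\mathbf H\cap GL(W)=\mathbf H\cap\mathcal A$. Proposition 4.3 gives SLPs for all elements of $H$. It also gives $|H^*:H|\lesssim1$, so $|H^*:H|<q$.

**The factor lies in $H^*$.** The connected group $\mathbf H$ contains the cocharacter defining $\mathbf U$ and $\mathbf P$. So $(\mathbf H\cap\mathbf U)(\mathbf H\cap\mathbf P)$ is dense in $\mathbf H$ [CGP, Proposition 2.1.8]. The morphism $u$ on $\mathbf H\cap\mathbf U\mathbf P$ thus sends a dense subset into the closed set $\mathbf H\cap\mathbf U$. Hence it takes all its values there, and $u(z)\in H^*\cap\mathbf U$.

**The factor lies in $H$.** We claim that every $y$-invariant subgroup $J\le\mathbf U\cap GL(W)$ has order a power of $q$. Filter $J$ by the amount $j\in\{1,2,3,4\}$ by which $u-1$ lowers degrees. The $j$-th quotient is an additive subgroup of $\bigoplus_i\operatorname{Hom}(W_i,W_{i-j})$ that is stable under multiplication by $b^{-j}$. This scalar has order at least $(q-1)/(4d)>\sqrt q$, so it generates $\mathbb F_q$ over $\mathbb F_p$. Each quotient is therefore an $\mathbb F_q$-space, which proves the claim.

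Apply the claim to $H\cap\mathbf U$ and $H^*\cap\mathbf U$. The index between them is a power of $q$ and is less than $q$, so they are equal. ∎

### Generating a unipotent radical

Let $P_+\le S$ be the stabilizer of $\langle v_+\rangle$. Let $Q\le S$ be the unipotent radical of the opposite parabolic subgroup defined by $\lambda$. On $W$ we have $P_+\le\mathbf P$ and $Q\le\mathbf U$. Let $M\le S$ be the image of the quasisimple classical group of $V_1$. It centralizes $y$ and normalizes $Q$.

We use three standard properties of these groups.

1. $Q$ acts regularly on the points in the $S$-orbit of $\langle v_+\rangle$ that have nonzero $v_+$-coordinate. These form a proportion $1-O(1/q)\ge3/4$ of the orbit. So $s\in QP_+$ exactly when $sv_+$ has nonzero $v_+$-coordinate.
2. Taking the $V_1$-component of $uv_+$ gives an $M$-equivariant epimorphism $Q\to V_1$. Its kernel $Q_0$ is centralized by $M$, and $V_1$ is an irreducible $\mathbb F_pM$-module.
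3. $[Q,M]=Q$. Indeed, $Q_0=1$ in the linear and orthogonal cases, and $Q_0=Q'$ in the unitary and odd-characteristic symplectic cases. For symplectic groups in characteristic 2, $Q$ is the indecomposable orthogonal module for $M$.

It follows that **the $M$-conjugates of any $u\in Q\setminus Q_0$ generate $Q$**. For if they generate $J$, then $JQ_0=Q$ by (2), and so $Q=[Q,M]=[J,M]\le J$.

**Lemma 7.3.** *In polynomial time one can find, with SLPs, generators of a group $R$ with $Q\le R\le S\cap\mathbf U$.*

*Proof.* Choose $h\in S$ and $i\in\{1,\dots,5\}$ uniformly, and put $z=hy^ih^{-1}$. If $u(z)$ exists, add it to the list of generators, with an SLP from Lemma 7.2. We show that polynomially many trials suffice.

First we show that $u(z)\in Q\setminus Q_0$ with probability at least $1/10$. Lift $h$ to $V_0$ and write $h^{-1}v_+=\alpha v_++w+\beta v_-$, with $w\in V_1$. By (1), $\alpha\ne0$ with probability at least $3/4$. Also $hv_+\notin\langle v_+,v_-\rangle$ with probability at least $3/4$. Suppose both hold, and consider
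$$h\lambda(t)h^{-1}v_+=t\alpha\,hv_++hw+t^{-1}\beta\,hv_-.$$
Its $v_+$-coordinate equals $1$ at $t=1$, so it vanishes for at most two values of $t$. Its $V_1$-component has a nonzero coefficient of $t$, so it too vanishes for at most two values. One of the five distinct elements $b,b^2,\dots,b^5$ avoids all these values. For that exponent, (1) and (2) give $z\in QP_+$ and $u(z)\in Q\setminus Q_0$.

Now fix a proper subgroup $J<Q$ and an element $u\in Q\setminus Q_0$. Some conjugates $u^{m_1},\dots,u^{m_r}$ generate $Q$, with $m_j\in M$ and $r\le\log_2|Q|$. For every $m\in M$, at least one $u^{m_jm}$ then lies outside $J$. Hence a uniform $M$-conjugate of $u$ lies outside $J$ with probability at least $1/r$.

The distribution of $u(z)$ is invariant under conjugation by $M$. So, until the current group contains $Q$, each trial enlarges its intersection with $Q$ with probability at least $1/(10\log_2|Q|)$. At most $\log_2|Q|$ enlargements are possible. ∎

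**Proposition 7.4.** *If $l>8$, a step for $S$ can be constructed in polynomial time.*

*Proof.* Let $P=S\cap\mathbf P$. Membership in $P$ is read off from the matrix on $W$. When the guesses are correct, $P\neq S$ because $1\ne Q\le\mathbf U$. In any case we can check that $P\ne S$ on the generators.

Given $s\in S$, compute $u(s)$ if it exists. Then use Corollary 3.3 to look for an SLP for $u(s)$ in the $p$-group $R$. If one is found, then $u(s)\in S$, and hence $u(s)\in sP$.

This procedure depends only on $sP$. It succeeds whenever $s\in QP_+$, which by (1) has probability at least $3/4$. So it is a good candidate, and Section 5 turns it into a step. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* Propositions 3.2, 6.1 and 7.4 construct a step for every nontrivial subgroup of $GL_n(\mathbb F_p)$. Lemma 2.1 then solves the word problem. All groups in the sifting chain lie in the original $GL_n(\mathbb F_p)$, so the dimensions of the auxiliary modules do not accumulate.

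To compute the order, apply Proposition 3.2 to obtain $\varphi:G\to\bar G$ and $|\bar G|$. We now have a step for $\bar G$ with trivial subgroup in both cases. In case (b) this is because $\bar G$ is a matrix group, whose word problem we have just solved. As in Lemma 2.1, we obtain generators of $\ker\varphi$. Repeat with the kernel, at most $n^2\log_2p$ times, and multiply the orders of the quotients. ∎

*Proof of Corollary 2.* Answer the oracle calls with Shor's algorithm [Sh]. ∎

*Proof of Corollary 3.* Every field submitted to the oracle has degree $(2nf)^{O(1)}$ over $\mathbb F_p$. Kleinjung and Wesolowski [KW, Theorem 1.1] compute discrete logarithms in $\mathbb F_{p^k}$ in expected time $(pk)^{2\log_2k+O(1)}$. Use their algorithm, with a time limit and repetition, as the oracle. ∎
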